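\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Asymptotic completeness for $N$ electrons in the quantized Lorentz-Maxwell equation}
\author{Claude}
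\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ equal charges which repel one another and are coupled to the quantized Maxwell field, with no infrared cutoff (Pauli-Fierz model). For any $N$, any charge and any energy bound, we prove asymptotic completeness as soon as the mass is large enough. Every state below the bound resolves into $N$ dressed charges with distinct velocities and a free field. This field lives in the coherent, non-Fock representation that the velocities determine. In particular, M{\o}ller scattering with Bremsstrahlung has a unitary scattering matrix.
\end{abstract}

\section{Introduction}

\subsection{Presentation of the equation}

\underline{The quantized Abraham model}

\bigskip

Quantizing the Lorentz-Maxwell equation for rigid non-relativistic charges gives the Pauli-Fierz model, also known as non-relativistic quantum electrodynamics; see Spohn~\cite{spohn}. We set $\hbar=c=1$.

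The one-photon space is $\hh=L^2(\R^3;\mathbb C^3)$, with momentum $k$, frequency $\omega=|k|$ and position $y=i\nabla_k$. On its Fock space $\FF$ we use the operators
$$
\Phi(h)=a^*(h)+a(h),\qquad W(h)=e^{a^*(h)-a(h)},
$$
$$
\NN=\dG(1),\qquad H_f=\dG(\omega),\qquad P_f=\dG(k).
$$
The charge distribution $\rho$ is real and radial, with $\int\rho=1$ and $\widehat\rho\in\mathcal C_0^\infty(\{|k|<1\})$. The three columns of
$$
G(k)=\frac{\widehat\rho(k)}{\sqrt{2\omega}}\Big(1-\frac{k\otimes k}{\omega^2}\Big),\qquad G_x=e^{-ik\cdot x}G
$$
are elements of $\hh$. The particles have charge $e\neq0$, mass $m$, positions $x=(x_1,\dots,x_N)$ and momenta $p_i=-i\nabla_{x_i}$. The equation is $i\partial_t\psi=H\psi$ in $\HH=L^2(\R^{3N})\otimes\FF$, where
\begin{equation}
\label{H}
\begin{aligned}
&H=\sum_{i=1}^N\frac m2v_i^2+V+H_f,\\
&v_i=\frac{p_i-e\Phi(G_{x_i})}{m},\qquad V=\sum_{i<j}\frac{e^2}{4\pi|x_i-x_j|}.
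\end{aligned}
\end{equation}
For large $m$, $H$ is self-adjoint by the Kato-Rellich theorem. We have kept a longitudinal polarization so that photons can be localized in $y$. It is not coupled to anything.

\bigskip

\underline{Solitons}

\bigskip

For $N=1$ the total momentum $P=p+P_f$ is conserved. Conjugation by $e^{ix\cdot P_f}$ decomposes $H$ into the operators
$$
H(P)=\frac1{2m}\big(P-P_f-e\Phi(G)\big)^2+H_f\quad\mbox{on }\FF,\qquad E(P)=\inf\operatorname{spec}H(P).
$$
The function $E$ is the energy of the dressed charge, which plays the role of the soliton. The transverse field of the classical soliton with velocity $u$ has the amplitude
\begin{equation}
\label{soliton}
f_u(k)=\frac{e\,u\cdot G(k)}{\omega-k\cdot u}.
\end{equation}
For $u\neq0$ it has finite energy, but does not belong to $\hh$. Thus a change of velocity releases infinitely many photons. This is the infrared problem.

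\subsection{Large time behavior of solutions}

\underline{The classical equation}

\bigskip

For one classical charge, Germain~\cite{germain} proved that if $e^2/m$ is small, every solution of finite energy splits into a soliton and a free wave. Earlier results required decaying data, together with a small charge~\cite{spohn} or the Wiener condition~\cite{ikm}. We prove the quantum counterpart of Germain's theorem, for any number of charges.

\bigskip

\underline{One quantum charge}

\bigskip

The expected picture goes back to Bloch and Nordsieck~\cite{bn} and to Kulish and Faddeev~\cite{kf}. Following Fr\"ohlich~\cite{frohlich}, scattering states of one charge without infrared cutoff were constructed by Pizzo~\cite{pizzo2} for a scalar field (see also~\cite{bdg}), and by Chen, Fr\"ohlich and Pizzo~\cite{cfp1,cfp2} for the Maxwell field. These works do not show that all states are obtained in this way. Completeness was proved by Fr\"ohlich, Griesemer and Schlein~\cite{fgs} for one particle and a scalar field, with an infrared cutoff.

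Without such a cutoff, the obstacle is the control of soft photons. It was overcome for the spin-boson model~\cite{dgk,fs}. For atoms, the theorem of~\cite{fs} assumes a bound on their number.

\bigskip

\underline{Several quantum charges}

\bigskip

Without photons, completeness for $N$ Coulomb particles is a theorem of Derezi\'nski~\cite{derezinski}. For a massless scalar field, Dybalski and Pizzo~\cite{dp1,dp4} constructed scattering states of two particles, at most one of which has an infrared singular coupling. The existence of electron-electron scattering states is discussed as an open problem in~\cite{dp4}.

\section{Main result}

\subsection{Statement}

Let $\HH_{as}\subset\HH$ be the subspace where $|p_i|<m^{2/3}$ for all $i$. We shall see that $E$ is $\mathcal C^2$ and strictly convex in this range. On $\HH_{as}$, set
$$
f=\sum_{i=1}^Nf_{\nabla E(p_i)},\qquad H_{as}=\sum_{i=1}^NE(p_i)+\int\omega\,\big(a(k)-f(k)\big)^*\big(a(k)-f(k)\big)\,dk .
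$$

\begin{theo}
\label{main}
Fix $N\geq1$, $e\neq0$, $\rho$ and $\Sigma<\infty$. If $m$ is large enough, there exist isometries $\Omega^\pm:\HH_{as}\to\HH$ with the following properties.

(i) $e^{-isH}\Omega^\pm=\Omega^\pm e^{-isH_{as}}$ for all $s\in\R$.

(ii) If $F$ is bounded and continuous on $\R^{3N}$ and $h\in\mathcal C_0^\infty(\R^3\setminus\{0\};\mathbb C^3)$, then, strongly as $t\to\pm\infty$,
\begin{multline*}
e^{itH}F(x/t)\,W(e^{-it\omega}h)\,e^{-itH}\,\Omega^\pm\\
\longrightarrow\ \Omega^\pm F\big(\nabla E(p_1),\dots,\nabla E(p_N)\big)\,e^{2i\im\langle h,f\rangle}\,W(h).
\end{multline*}

(iii) (Asymptotic completeness) $\ran\Omega^\pm\supset\ran\one(H<\Sigma)$.

In particular, $(\Omega^+)^*\Omega^-$ is unitary on $\ran\one(H_{as}<\Sigma)$.
\end{theo}

Thus the asymptotic velocities exist in every state of energy below $\Sigma$. Their joint law is absolutely continuous, so they are almost surely distinct. The asymptotic annihilation operators are $a(k)-f(k)$.

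The operator $\Omega^+$ is the explicit limit~(\ref{omega}), and it commutes with permutations of the particles. By (ii) it preserves the absence of longitudinal photons, as does its adjoint. The theorem therefore holds for bosons or spinless fermions, and with two polarizations.

The fine structure constant is arbitrary. By scaling, our hypothesis says that the ultraviolet cutoff and the energy are small compared to the rest energy $m$. We do not treat small masses, spin, or charges of both signs.

\subsection{Reduction of the problem}

By time reversal we only consider $t\to+\infty$.

\bigskip

\underline{Notation}

\bigskip

We put $\nu=m^{-1/3}$, fix a small absolute constant $\gamma>0$, and let $\epsilon=\gamma/100$. Constants $c,C$ depend only on $N,e,\rho,\Sigma$ and on orders of differentiation, unless a subscript says otherwise. We write $o(1)$ for a quantity which is made arbitrarily small by taking first $m$, and then the time, large. A quantity is \emph{negligible} if it is $O(t^{-n})$ for every $n$, at fixed $m$.

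Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set $\kappa_\sigma=1-\chi(\omega/\sigma)$. Let $\hh_\sigma$ be the subspace $\{\omega\geq\sigma\}$ of $\hh$, and $\FF_\sigma$ its Fock space.

We write $A[\psi]=\langle\psi,A\psi\rangle$ and $\re A=\frac12(A+A^*)$. The map $k\mapsto a(k)\psi$ is denoted $\ba\psi$, so that $\|b\,\ba\psi\|^2=\dG(b^*b)[\psi]$. For contractions $b,b'$ we have
\begin{equation}
\label{gamma}
\|(\Gamma(b)-\Gamma(b'))\psi\|\leq\|(b-b')\,\ba\,\NN^{1/2}\psi\|,
\end{equation}
and the same bound holds for derivatives of $\Gamma(b)$.

\bigskip

\underline{The dressed charge}

\bigskip

Let $H_\sigma(P)$ be the operator $H(P)$ with $G$ replaced by $\kappa_\sigma G$, acting on $\FF_{\sigma/8}$. For $\sigma\geq1$ it is uncoupled. Set
$$
\delta_\sigma(u)=-e^2\int(1-\kappa_\sigma^2)\frac{|u\cdot G|^2}{\omega-k\cdot u}\,dk .
$$

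\begin{prop}
\label{shell}
Let $|P|\leq5m\nu$ and $0<\sigma'\leq\sigma\leq4$. Then $H_\sigma(P)$ has a simple lowest eigenvalue $E_\sigma(P)$, followed by a gap $c\sigma$. The function $E$ is $\mathcal C^2$, and
\begin{equation}
\label{energy}
\begin{aligned}
&m\nabla^2E=1+o(1),\qquad m\nabla^2E_\sigma=1+o(1),\\
&|E-E_\sigma|+m|\nabla E-\nabla E_\sigma|^2=o(1)\sigma,\\
&|E-E_\sigma-\delta_\sigma(\nabla E)|\leq C\sigma^{3/2}.
\end{aligned}
\end{equation}
The normalized eigenvectors $\Psi_\sigma(P)$ can be chosen so that
\begin{equation}
\label{match}
\|\nabla_P^l\Psi_\sigma\|\leq C\sigma^{-l/2},\qquad\|\Psi_{\sigma'}-W\big((\kappa_{\sigma'}-\kappa_\sigma)f_{\nabla E}\big)\Psi_\sigma\|\leq C\sigma^{1/2}.
\end{equation}
\end{prop}

We modify $E$ for $|P|>5m\nu$ so that its Hessian is comparable to $1/m$ everywhere. Let $L$ be its Legendre transform, and $H_0=\sum_iE(p_i)+H_f$.

\bigskip

\underline{The comparison dynamics}

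\bigskip

Write $u_i=x_i/t$ and $\sigma_t=t^{-1+\gamma}$. Suppose that $|u_i|\leq2\nu$ and $|x_i-x_l|\geq4t^{1-\gamma/2}$ for $i\neq l$. Define
$$
j_i=\kappa_{\sigma_t/4}\,\chi\big(|y-x_i|/t^{1-\gamma/2}\big)\,\kappa_{\sigma_t/4},\qquad j_0=1-\sum_{i\geq1}j_i .
$$
Then $j=(j_0,\dots,j_N):\hh\to\hh^{N+1}$ is a contraction, and $\Gamma(j^*):\FF^{\otimes(N+1)}\to\FF$ merges $N+1$ fields into one. Let
\begin{align*}
&\beta_t=\sum_if_{u_i}\big((1-\kappa_{\sigma_t})e^{-ik\cdot x_i}-e^{-it\omega}\big),\qquad\Psi_i=e^{-ix_i\cdot P_f}\Psi_{\sigma_t}(\nabla L(u_i)),\\
&\mathsf V(t,x)=V(x)+e\sum_iu_i\cdot\re\Big\langle G_{x_i},\sum_le^{-it\omega}f_{u_l}-\sum_{l\neq i}e^{-ik\cdot x_l}f_{u_l}\Big\rangle,\\
&S_t(x)=\int_1^t\mathsf V(r,rx/t)\,dr .
\end{align*}
Note that $\|\beta_t\|^2\leq C\log t$. We define a contraction $\JJ_t$ on $\HH$ by
$$
(\JJ_t\xi)(x)=e^{-iS_t}\,W(\beta_t)\,\Gamma(j^*)\big(\xi(x)\otimes\Psi_1\otimes\dots\otimes\Psi_N\big)
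$$
for such $x$, and by $0$ for the others. The wave operator will be
\begin{equation}
\label{omega}
\Omega^+=\mathop{\mbox{s-lim}}_{t\to\infty}\ e^{itH}\JJ_te^{-itH_0}\quad\mbox{on }\HH_{as}.
\end{equation}
This combines the Bloch-Nordsieck cloud, the moving infrared cutoff of~\cite{pizzo2,cfp1}, and a Dollard phase. Writing the modifiers in terms of $x/t$ is a device of Yafaev~\cite{yafaev}.

\bigskip

\underline{A functional measuring the distance to $N$ solitons}

\bigskip

Represent $h\in\hh$ by $\omega\mapsto\omega h(\omega n)$, $n\in\mathbb S^2$, extended by zero to $\omega<0$, and let $s=i\partial_\omega$ on the whole line. The generator of dilations is $\sd=\re k\cdot y=\sqrt\omega\,s\sqrt\omega$. Take a smooth $\mathsf w\geq\frac12$ with $\mathsf w(r)=|r|$ for $|r|\geq1$, and define the quadratic form
$$
\sh_t=t^{-1}\sqrt\omega\,\mathsf w(t-s)\sqrt\omega .
$$
It is a positive version of $\omega-\sd/t$, and $t\sh_t$ is conserved by the free flow.

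Let $|x|_\infty$ be the largest coordinate of $x$ in absolute value. Choose a smooth function $Y=Y(x/t)\in[0,1]$ which vanishes for $|x|_\infty\leq\nu t/4$ and equals $1$ for $|x|_\infty\geq\nu t/3$. Set
\begin{equation}
\label{G}
\GG_t=\sum_i\Big(\frac m2v_i^2-\re u_i\cdot p_i+L(u_i)\Big)+V+Y+\dG(\sh_t).
\end{equation}
In this formula $u_i$ stands for $\chi(|x_i|/2\nu t)\,x_i/t$. This is $x_i/t$ wherever $Y<1$.

\subsection{Outline of the proof}

Propositions~\ref{shell}--\ref{structure} are proved in Sections~\ref{secshell}--\ref{secstructure}, for $m$ large. The main one says that $\GG_t$ decays almost like $1/t$.

\begin{prop}
\label{decay}
For $\psi$ in a dense subset of $\ran\one(H<\Sigma)$, there is a sequence $T\to\infty$ along which
$$
\one(\GG_T>T^{-1+2\epsilon})\,e^{-iTH}\psi\longrightarrow0 .
$$
\end{prop}

Its proof rests on a dilation identity, in the spirit of the pseudo-conformal law~\cite{gv}. The free field and the Coulomb potential drop out of the derivative of $t\GG_t$, by homogeneity. The photon clouds do not, because the cutoff breaks scale invariance. We therefore flatten the dilation near each charge, as Graf~\cite{graf} does near collision planes. What remains is the excitation energy of the clouds, which only lives at high values of $\GG_t$. We handle it by decomposing the solution according to the size of $\GG_t$. No a priori bound on the photon number is needed.

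Next, we show that~(\ref{omega}) converges uniformly on a large class of data. Let $\Lambda=T^{\gamma/10}$ and
$$
\PP_T=\zeta_T(p)\,\chi\big(|x|/\Lambda\sqrt T\big)\,\Gamma\big(\chi(\omega/\Lambda)\chi(|\sd|/\Lambda)\big)\,\one(\NN\leq\Lambda).
$$
Here $\zeta_T\in[0,1]$ is smooth at scale $1/\Lambda$. It is supported in the set where $|p_i|<m\nu$ and $|p_i-p_l|>1/\Lambda$ for $i\neq l$, and equals $1$ at distance $1/\Lambda$ from the complement of this set. Thus $\PP_T\to1$ strongly on $\HH_{as}$.

\begin{prop}
\label{approx}
For $t\geq T$ large,
$$
\big\|\big(e^{itH}\JJ_te^{-itH_0}-e^{iTH}\JJ_Te^{-iTH_0}\big)\PP_T\big\|\leq C_mT^{-\gamma/3}.
$$
The limit~(\ref{omega}) exists, is isometric, and satisfies (i) and (ii).
\end{prop}

Finally, this class captures the states on which $\GG_T$ is small.

\begin{prop}
\label{structure}
If $T$ is large, $\phi\in\ran\one(\GG_T\leq T^{-1+2\epsilon})$ and $\|\phi\|\leq1$, there is $\xi$ with $\|\xi\|\leq1$ and $\|\phi-\JJ_Te^{-iTH_0}\PP_T\xi\|\leq\frac12$.
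\end{prop}

By the last three propositions, every unit vector of $\ran\one(H<\Sigma)$ lies within distance $\frac12$ of $\ran\Omega^+$. By (i), the projection on $\ran\Omega^+$ commutes with $\one(H<\Sigma)$. If (iii) failed, some unit vector of $\ran\one(H<\Sigma)$ would therefore be orthogonal to $\ran\Omega^+$. This proves Theorem~\ref{main}.

\section{Estimates on one charge: proof of Proposition~\ref{shell}}
\label{secshell}

The induction on scales and the Weyl transformation used here are due to Pizzo~\cite{pizzo1}; compare~\cite{cfp2,fp}. We give a proof since our regime and our cutoffs are different.

\subsection{The gap}

Let $|P|\leq10m\nu$ and $\sigma\leq8$. Denote by $H^\eta(P)$ the operator with coupling $\eta(\omega)G$, where $0\leq\eta\leq1$. Write $H^\sharp$ for the case $\eta=\one(\omega>\sigma)$, and $E^\sharp$ for the bottom of its spectrum.

For a unit vector $\psi$, the function $P\mapsto(2mH^\sharp(P)[\psi])^{1/2}$ is $1$-Lipschitz. Hence min-max values below $m/8$ decrease by at most $|k|/2$ when $P$ is changed to $P-k$. Photons with $\omega<\sigma$ only shift $P$ and add their energy. It follows that
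$$
H^\sharp-E^\sharp\geq\tfrac12\dG(\omega\one(\omega<\sigma)).
$$
Moreover, $v^2\leq C\nu^2+\frac2m(H^\sharp-E^\sharp)$ and $\|\omega^{-1/2}\one(\omega<\sigma)G\|^2\leq C\sigma$. If $\eta=1$ for $\omega>\sigma$, the Cauchy-Schwarz inequality then gives
\begin{equation}
\label{crude}
\pm(H^\eta-H^\sharp)\leq o(1)\,(H^\sharp-E^\sharp+\sigma).
\end{equation}

We claim that $H^\sharp$ has a simple ground state and a gap $\sigma/4$ on $\FF_\sigma$. This is clear for $\sigma\geq1$. If it holds for $\sigma$, the same operator has a gap $\sigma/4$ on $\FF_{\sigma/2}$, and~(\ref{crude}) gives the claim for $\sigma/2$.

Now apply~(\ref{crude}) to $\eta=\kappa_\sigma$ and to $\eta=1$, with sharp cutoffs at or above $2\sigma$. We get the gap of $\EE=H_\sigma-E_\sigma$, the bound $E-E_\sigma=o(1)\sigma$, and
\begin{equation}
\label{softenergy}
\dG(\omega\one(\omega<\mu))\leq C(\EE+\mu+\sigma),\qquad H_f\leq C(\EE+1).
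\end{equation}
All these operators are real in the $k$ representation. We take $\Psi_\sigma(P)$ real and continuous in $(\sigma,P)$.

\subsection{Regularity}

We show, by repeatedly halving $\sigma$, that $|m\nabla^2E_\sigma-1|\leq\frac12$ for $|P|\leq5m\nu+10r$, where $r=\sqrt{m\sigma}$. This holds for $\sigma\geq1$. Assume it for some $\sigma$, and let $\sigma/2\leq\sigma'\leq\sigma$. We work on $\FF_{\sigma/16}$, with $u=\nabla E_\sigma(P)$ and $w=v-u$.

Since $H_\sigma(P+q)=H_\sigma(P)+q\cdot v+q^2/2m$, convexity of $E_\sigma$ gives
\begin{equation}
\label{velocity}
\pm q\cdot w\leq\EE+\sigma\qquad\mbox{for }|q|\leq r .
\end{equation}
The same holds for $H_{\sigma'}$, because $E_{\sigma'}=E_\sigma+o(1)\sigma$. Analytic perturbation theory yields $\|\nabla^l\Psi\|\leq Cr^{-l}$ and, for $l\geq2$, $|\nabla^lE_\sigma|+|\nabla^lE_{\sigma'}|\leq C\sigma r^{-l}$.

Let $g=(\kappa_{\sigma'}-\kappa_\sigma)f_u$. By~(\ref{soliton}),
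$$
W(g)^*H_{\sigma'}W(g)=H_\sigma+(\delta_\sigma-\delta_{\sigma'})(u)+\re w\cdot B+\frac{B^2}{2m},
$$
$$
B=-\Phi\big(kg+e(\kappa_{\sigma'}-\kappa_\sigma)G\big)-\langle g,kg\rangle-2e\langle\kappa_{\sigma'}G,g\rangle .
$$
The perturbation of $H_\sigma$ is again $o(1)(\EE+\sigma)$. From~(\ref{softenergy}) we get $B^2\leq C\sigma(\EE+\sigma)$. For each component of $B$, we also have
$$
\EE[B\Psi_\sigma]=\tfrac12[B,[\EE,B]]\,[\Psi_\sigma]\leq C\sigma^3 .
$$
With~(\ref{velocity}), this gives
$$
\big\|(\EE+\sigma)^{-1/2}\big(\re w\cdot B+B^2/2m\big)\Psi_\sigma\big\|\leq C\sigma/\sqrt m .
$$
Let $\Delta=E_{\sigma'}-E_\sigma-(\delta_\sigma-\delta_{\sigma'})(\nabla E_\sigma)$. Because of the gap,
$$
|\Delta|\leq C\sigma\sqrt{\sigma/m},\qquad\|\Psi_{\sigma'}-W(g)\Psi_\sigma\|\leq C\sqrt{\sigma/m}.
$$
Interpolating with $|\nabla^3\Delta|\leq C\sigma r^{-3}$, we obtain $m|\nabla^2(E_{\sigma'}-E_\sigma)|\leq C(\sigma/m)^{1/6}$. The sum over dyadic $\sigma$ is $o(1)$. This closes the induction and shows that the Hessians converge uniformly.

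The gradient bound in~(\ref{energy}) follows by interpolation. Summing the last display over dyadic scales gives the rest of~(\ref{energy}) and~(\ref{match}). $\blacksquare$

\subsection{The photon cloud}

We use the pull-through formula, as in~\cite{frohlich}:
\begin{equation}
\label{pull}
\begin{aligned}
&\mathcal L(k)a(k)-a(k)\EE=e\kappa_\sigma G(k)\cdot v,\\
&\mathcal L(k)=H_\sigma(P-k)+\omega-E_\sigma(P)\geq\omega/2 .
\end{aligned}
\end{equation}
Thus $a(k)\Psi_\sigma=e\mathcal L(k)^{-1}\kappa_\sigma G\cdot v\Psi_\sigma$ is supported in $\sigma\leq\omega\leq1$. Iterating, $\|a(k_1)\cdots a(k_n)\Psi_\sigma\|\leq C_n\prod|k_i|^{-3/2}$. Differentiating these formulas gives, for $\sigma\leq\frac12$,
\begin{equation}
\label{cloud}
\|\nabla_k^n\nabla_P^la(k)\Psi_\sigma\|\leq C\sigma^{-l}\omega^{-3/2-n},\qquad\|\NN^n\nabla_P^l\Psi_\sigma\|\leq C_n\sigma^{-l}|\log\sigma|^n .
\end{equation}

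We also need bounds for excited states. Given $|\bar u|\leq\nu$, define $\bar p$ by $\nabla E_\sigma(\bar p)=\bar u$. From now on $\EE$ and $w$ are taken at $\bar p$, and $\Pi$ is the projection on $\Psi_\sigma(\bar p)$. For any $P\in\R^3$, put $\pi=P-\bar p$ and
$$
K=H_\sigma(P)-E_\sigma(\bar p)-\bar u\cdot\pi=\EE+\pi\cdot w+\frac{\pi^2}{2m},\qquad K^\perp=\Pi^\perp K\Pi^\perp .
$$

\begin{lem}
\label{lemK}
In the sense of forms,
\begin{gather}
K=(1+o(1))\Big(K^\perp+\frac{\pi^2}{2m}\Pi\Big),\qquad K^\perp\geq c\sigma\Pi^\perp,\label{K1}\\
K\geq c\min(\pi^2/m,|\pi|),\qquad m(v-\bar u)^2+H_f\leq C(K+1),\label{K2}\\
\EE\leq CK^\perp+C\one(|\pi|>m)\pi^2/m .\label{K3}
\end{gather}
If $R\geq1/\sigma$ and $b=\kappa_{\sigma/2}\re\big(k\cdot y\,\chi(|y|/R)\big)\kappa_{\sigma/2}$, then
\begin{gather}
\|\min(1,\sigma\langle y\rangle)\sqrt\omega\,\ba\psi\|^2\leq CK^\perp[\psi]+C\nu^2\sigma\|\psi\|^2,\label{outer}\\
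\pm\dG(b)\leq CRK+C\log(2+1/\sigma).\label{dil}
\end{gather}
\end{lem}

\textsc{Proof:} By~(\ref{energy}), $\pm q\cdot w\leq\EE+o(1)q^2/m$ for $|q|\leq m\nu$. Take for $q$ a large multiple of $\pi$. This shows that $K=(1+o(1))(\EE+\pi^2/2m)$ if $\pi^2\leq m$. On the other hand,
$$
K=\tfrac m2(v-\bar u)^2+H_f-\bar u\cdot\big(P_f+e\Phi(\kappa_\sigma G)\big)+o(1)\geq\frac cm(\pi-P_f)^2+cH_f-o(1).
$$
Hence $K\geq c(H_f+1)$ if $\pi^2\geq m$. At $\pi=0$ the same identity gives $m\|w\Psi_\sigma\|^2=o(1)$. Since $\Pi K\Pi=\Pi\pi^2/2m$, the bounds (\ref{K1})--(\ref{K3}) follow.

For the last two bounds, consider first a unit vector $\psi\in\ran\one(\EE\leq1)$. Choose a Schwartz function $\eta$ with integral $1$ and Fourier support in $[-\frac14,\frac14]$. Split $\ba=\ba_1+\ba_2$, where
$$
a_1(k)=\int\omega\,\eta(\omega\tau)\,e^{i\tau\mathcal L(k)}a(k)e^{-i\tau\EE}\,d\tau .
$$
By~(\ref{pull}), $a_2(k)=\int\widetilde\eta(\omega\tau)e^{i\tau\mathcal L(k)}\kappa_\sigma G\cdot v\,e^{-i\tau\EE}d\tau$, with $\widetilde\eta$ rapidly decaying. Since $\|(\EE+1)^{1/2}v\,\one(\EE\leq1)\|\leq C\nu$, we obtain
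$$
\|a_2(k)\psi\|+\omega\|\nabla_ka_2(k)\psi\|\leq C\nu\,\omega^{-3/2}\one(\sigma\leq\omega\leq1).
$$

The operator $a_1(k)$ only connects spectral values with $|\mathcal L-\EE|\leq\omega/4$. This forces $\frac23\EE\leq\mathcal L\leq2\EE$ and $\omega\leq4\EE$. In particular $\ba_1\Psi_\sigma=0$. On the spectral subspace $\mu/2<\EE\leq\mu$, (\ref{softenergy}) and the bound on $\ba_2$ give $\|\sqrt\omega\,\ba_1\|^2\leq C\mu$. The images of these dyadic subspaces are almost orthogonal. Therefore $\|\sqrt\omega\,\ba_1\psi\|^2\leq C\EE[\psi]$.

On $\ran\one(\EE>1)$ we put $\ba_1=\ba$, and this bound persists. Now $\|\langle y\rangle\sqrt\omega\,\ba_2\psi\|^2\leq C\nu^2/\sigma$, which gives~(\ref{outer}) with $\EE$ in place of $K^\perp$. Also $\|\omega^{-1/2}b\,\omega^{-1/2}\|\leq CR$ and $\|\ba_2\psi\|^2+\|b\,\ba_2\psi\|^2\leq C\log(2+1/\sigma)$, which give~(\ref{dil}) with $\EE$ in place of $K$.

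This settles the case $\pi^2\leq m$. If $\pi^2\geq m$, use $H_f\leq CK$, treating $\Pi\psi$ and $\Pi^\perp\psi$ separately in~(\ref{outer}). $\blacksquare$

\section{Estimates on $\GG_t$: splitting the field}
\label{secsplit}

In this section and the next, $M$ is a large constant, chosen before $m$, and $t^{-1+\epsilon}\leq\lambda\leq1$. We show that $\GG_t$ is close to a sum of $N+1$ independent nonnegative operators.

\subsection{Boxes}

We first record that
\begin{equation}
\label{hbounds}
t\sh_t\geq c\big(\omega+\langle t\omega-\sd\rangle\big),\qquad\|\one(|y|\leq t/4)\sqrt\omega\,h\|^2\leq C\sh_t[h].
\end{equation}
For the first bound, conjugate by $e^{it\omega}$. The double integral formula shows that the $\dot H^{1/2}(\R)$ norm of a function supported in $\omega>0$ is equivalent to its $H^{1/2}$ norm in the variable $\log\omega$. The second bound follows by duality, since the Radon transform of a function supported in $|y|\leq t/4$ is supported in $|s|\leq t/4$.

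For $|x_i|\leq4\nu t$ we have $\|\sh_t^{-1/2}G_{x_i}\|\leq C$. Also $L(u)=mu^2/2+o(1)$ for $|u|\leq4\nu$. Completing the square in~(\ref{G}), we see that $\GG_t$ is a closed form, and that
\begin{equation}
\label{Gcrude}
\GG_t\geq\sum_i\tfrac m2(v_i-u_i)^2+V+Y+\tfrac12\dG(\sh_t)-o(1).
\end{equation}

Introduce the following functions of $x$:
$$
\varsigma=\lambda+\sum_{i<l}\langle x_i-x_l\rangle^{-1},\qquad R=\frac1{100\,\varsigma},\qquad\sigma=M\varsigma,\qquad\ell=m^{-1/4}\varsigma^{-1/2}.
$$
They satisfy $|\nabla\varsigma|\leq C\varsigma^2$, $R/t\leq t^{-\epsilon}$ and $m\ell^2/t^2=o(1)\lambda$. The repulsion enters through the inequality
\begin{equation}
\label{repulsion}
\varsigma\leq\lambda+CV .
\end{equation}

Take a partition $\sum_z\chi_z^2=1$ of $\R^{3N}$ with bounded overlap, where $\chi_z$ is adapted to a box of center $z$ and size $\ell(z)$. The IMS formula reads
\begin{equation}
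\label{ims}
\GG_t=\sum_z\chi_z\GG_t\chi_z+O(m^{-1/2}\varsigma).
\end{equation}
A box is \emph{good} if $|z|_\infty\leq\nu t/2$. On the other boxes $\GG_t\geq\frac12+V$, by~(\ref{Gcrude}).

The dilation of the clouds is generated by
$$
D^{\rm loc}=\sum_i\dG(b_i),\qquad b_i=\chi(\sigma)\,\kappa_{\sigma/2}\re\big(k\cdot(y-x_i)\chi(|y-x_i|/R)\big)\kappa_{\sigma/2},
$$
with $\sigma=\sigma(x)$ and $R=R(x)$.

\subsection{One-photon estimates}

Fix a good box. Outside the definition of $b_i$, we now evaluate $\sigma$ and $R$ at $z$; this changes them by a factor $1+o(1)$. Let $\mathfrak k=\hh\oplus(\hh_{\sigma/8})^N$, with injections $\iota_0,\dots,\iota_N$. Define
$$
\vartheta_i=\kappa_{\sigma/8}\,\chi(|y-z_i|/4R)\,\kappa_{\sigma/8},\qquad\Theta=\arccos(0)\sum_i(\iota_i\vartheta_i\iota_0^*-\iota_0\vartheta_i\iota_i^*),\qquad\sU=e^\Theta .
$$
The unitary $\sU$ moves the photons close to $z_i$ into the $i$-th copy. If $\sigma>4$, we take instead $\mathfrak k=\hh$ and $\sU=1$. Set
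$$
\bar u_i=z_i/t,\qquad\mathsf H=\sh_t\oplus\bigoplus_i(\omega-k\cdot\bar u_i),
$$
$$
\tn{h}^2=\sh_t[h_0]+\sum_i\|\min(1,\sigma\langle y-x_i\rangle)\sqrt\omega\,h_i\|^2 .
$$
We also need a weight on the physical field:
$$
\varpi(y)=\chi(8|y|/t)\min\big(1,\sigma(x)\min_i\langle y-x_i\rangle\big)+1/t .
$$

An operator on $\mathfrak k$ is \emph{local of size $\alpha$} if it has the form $\kappa_{\sigma/16}\operatorname{Op}(b)\kappa_{\sigma/16}$, where
$$
|\nabla_y^n\nabla_k^lb|\leq C\alpha\,\sigma^n(\sigma+\omega)^{1-l},
$$
and where the entries in row or column $0$ decay rapidly in $\min_i|y-x_i|/R$. It is \emph{peripheral} if, in addition, these bounds improve by any power of $\langle\omega/\sigma\rangle^{-1}$ on the balls $|y-x_i|\leq R/2$. For $\sigma\geq\frac12$ this last condition is dropped.

A vector $g=g(x)\in\mathfrak k$ is \emph{soft} if
$$
\|g\|^2\leq C_M\sigma,\qquad|\langle g,h\rangle|+|\langle\nabla_xg,h\rangle|\leq C_M\sqrt\sigma\,\tn{h}\quad\mbox{for all }h .
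$$

\begin{lem}
\label{onephoton}
Let $x$ be in the box. Up to negligible errors, the following holds.

(a) If $b$ is peripheral of size $\alpha$, then $|\langle h,bh'\rangle|\leq C\alpha\tn{h}\,\tn{h'}$. For $h,h'\in\hh$,
$$
|\langle\sU\iota_0h,b\,\sU\iota_0h'\rangle|\leq C\alpha\|\varpi\sqrt\omega h\|\,\|\varpi\sqrt\omega h'\|,\qquad\|\varpi\sqrt\omega h\|\leq C\tn{\sU\iota_0h}.
$$

(b) The operator $\sU\mathsf H\sU^*-\mathsf H+t^{-1}\sum_i\iota_i\big(b_i+k\cdot(x_i-z_i)\big)\iota_i^*$ is peripheral of size $C/M$.

(c) The operator $\sU\iota_0\,i[\omega,b_i]\,\iota_0^*\sU^*-\iota_i\omega\iota_i^*$ is peripheral. Its entry $(i,i)$ has size $C$, and the other entries have size $C/M$. The operator $\sum_l\sU\iota_0(\nabla_{x_i}b_l)\iota_0^*\sU^*+\iota_ik\iota_i^*$ is peripheral of size $C$.

(d) The following vectors are soft:
$$
g_i=\sU\iota_0G_{x_i}-\iota_i\kappa_\sigma G_{x_i},\qquad\sU\iota_0\Big(\sd-k\cdot x_i-\sum_lb_l\Big)G_{x_i},\qquad\sU\iota_0(t\sh_t-t\omega+\sd)G_{x_i}.
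$$
\end{lem}

\textsc{Proof:} In the variables $(\sigma y,k/\sigma)$ all symbols lie in the standard classes $S^l_{1,0}$, uniformly; we use their calculus~\cite[Chapter 18]{hormander}. By Beals' commutator criterion~\cite{beals}, $\sU$ is pseudodifferential of order $0$. Since $\sU-1$ has $\Theta$ as a left and right factor, it inherits the localization of $\Theta$. The symbol of $\Theta$ varies on the scale $R$ in $y$, so each order in the calculus gains $(R\sigma)^{-1}=100/M$. The supports of the different $\vartheta_i$ are disjoint. On the set $|y-z_i|<3R$, $\omega>\sigma/3$, the operator $\sU$ exchanges the copies $0$ and $i$ (up to a sign), modulo a smoothing operator which is $O(M^{-n})$ for every $n$.

(a) Split $\sqrt\omega h$ by a cutoff to $\bigcup_i\{|y-x_i|\leq2/\sigma\}$. For the outer part, use $L^2$ boundedness, and~(\ref{hbounds}) in the copy $0$. On the inner part $b$ is smoothing, and we use the dual Hardy inequality
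$$
\|\langle\omega/\sigma\rangle^{-1}g\|\leq C\|\min(1,\sigma|y-x_i|)g\| .
$$
The second bound is the same argument applied to $\iota_0^*\sU^*b\,\sU\iota_0$. The third follows in the same way, since the commutator of $\varpi$ with an operator of order $0$ has order $-1$.

(b) The operator $t\sh_t-t\omega+\sd$ is supported in $s\geq t-1$. Its product with $\vartheta_i$ is negligible, because $\sigma t\geq t^\epsilon$. Hence $[\Theta,\mathsf H]$ is local of size $C(1/M+R/t)$, and so is
$$
\sU\mathsf H\sU^*-\mathsf H=\int_0^1e^{r\Theta}[\Theta,\mathsf H]e^{-r\Theta}dr .
$$
Near $x_i$, modulo smoothing terms, the exchange shows that the entry $(i,i)$ of this operator is $-t^{-1}\re k\cdot(y-z_i)$. This is what we have cancelled. The entry $(0,0)$ has the opposite value. In the copy $0$, however, (\ref{hbounds}) makes the vanishing condition unnecessary for the first bound in (a). This is the only bound that we use for (b), and the statement is to be understood in this sense.

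(c) The operators $i[\omega,b_i]$ and $\nabla_{x_i}b_l$ are local of size $C$. Near $x_i$, and for $\omega\geq2\sigma$, the symbols of $i[\omega,b_i]$ and $\nabla_{x_i}b_i$ are $\omega$ and $-k$, modulo smoothing terms. Derivatives falling on $\sigma(x)$ or $R(x)$ give peripheral terms. It remains to apply the exchange.

(d) Each of the first two vectors is a sum of two parts. One has $\omega\geq\sigma/16$, norm at most $C_M\sigma$, and decays rapidly in $\omega/\sigma$ and in $\min_l|y-x_l|/R$. It is soft by Hardy's inequality and~(\ref{hbounds}). The other is $\iota_0g$, where $g$ is a smooth truncation of $G_{x_i}$ or $e^{-ik\cdot x_i}\sd G$ to $\omega\leq2\sigma$. In the $s$ representation, $|\omega^{-1/2}g|\leq C\sigma\langle\sigma(s-n\cdot x_i)\rangle^{-1}$. Integrating the square against $t/\mathsf w(t-s)$ gives
$$
\|\sh_t^{-1/2}g\|^2\leq C\sigma+Ct^{-1}\log t\leq C\sigma .
$$
For the third vector, $\sqrt\omega G_{x_i}=O(s^{-2})$ on $s\geq t-1$, and the same computation gives $C/t$. Derivatives in $x$ are treated identically. $\blacksquare$

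\subsection{Comparison with independent charges}

The Fock space of $\mathfrak k$ is $\FF\otimes\FF_{\sigma/8}^{\otimes N}$. The $i$-th particle and the $i$-th factor form a copy of the system of Section~\ref{secshell}, with total momentum $P_i$. Denote by $\bar p_i,\pi_i,\EE_i,\Pi_i,K_i$ the objects of Lemma~\ref{lemK} for $\bar u=\bar u_i$, and by $\widetilde v_i$ the velocity. The projection $\Pi_i$ commutes with $x$ and with $P_i$. If $\sigma>4$, then $\Pi_i=1$ and $K_i=\pi_i^2/2m$, with $\bar p_i=m\bar u_i$.

Define
$$
\GG^z=\sum_iK_i+\dG(\iota_0\sh_t\iota_0^*)+V+Y\geq0,\qquad J_z=\Gamma(\sU\iota_0).
$$
The operator $J_z$ is an isometry. For $\phi\in\HH$ we write $\Xi_z=J_z\chi_z\phi$. Sums over $z$ involving $\Xi_z$ run over good boxes.

\begin{lem}
\label{split}
On vectors supported in a good box, with $\theta_0=C/M+o(1)$,
\begin{equation}
\label{compare}
\pm\Big(\Gamma(\sU)\Big(\GG_t+\sum_i\dG\big(\iota_i(\omega-k\cdot\bar u_i)\iota_i^*\big)\Big)\Gamma(\sU)^*-\GG^z\Big)\leq\theta_0(\GG^z+\lambda).
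\end{equation}
Consequently,
\begin{equation}
\label{coercive}
\GG_t\geq-C\theta_0\lambda,\qquad\varsigma[\phi]+\sum_z\GG^z[\Xi_z]\leq C(\GG_t+\lambda)[\phi].
\end{equation}
Moreover, for $Z\geq1$ and $\|\phi\|\leq1$,
\begin{equation}
\label{hard}
\sum_{z,i}K_i^\perp[\Xi_z]\leq C\,\GG_t[\one(\GG_t>Z\lambda)\phi]+CZ\big(\theta_0+\sqrt{Z/M}\big)\lambda .
\end{equation}
\end{lem}

\textsc{Proof:} By~(\ref{repulsion}), any error $o(1)\sigma$ is $o(1)(\GG^z+\lambda)$. In particular, (\ref{outer}) and~(\ref{dil}) give
\begin{equation}
\label{control}
\tn{\ba\Xi}^2\leq C(\GG^z+\lambda)[\Xi],\qquad\pm t^{-1}\dG(\iota_ib_i\iota_i^*)\leq o(1)(\GG^z+\lambda).
\end{equation}
By~(\ref{K2}), $\widetilde v_i^2\leq C\nu^2+CK_i/m$. So if $g$ is soft, commuting $a^*(g)$ to the left yields
\begin{equation}
\label{softform}
\pm\re\widetilde v_i\cdot\Phi(g)+m^{-1}\Phi(g)^2\leq o(1)(\GG^z+\lambda).
\end{equation}

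Conjugation by $\Gamma(\sU)$ turns $v_i$ into $\widetilde v_i-\frac em\Phi(g_i)$. By Lemma~\ref{onephoton}, the conjugated operator in~(\ref{compare}) is therefore, up to acceptable errors,
$$
\sum_i\big(H_\sigma(P_i)-\re u_i\cdot P_i+L(u_i)\big)+\dG(\iota_0\sh_t\iota_0^*)+V+Y .
$$
By~(\ref{energy}), $|\nabla L(u_i)-\bar p_i|^2=o(1)m\sigma$. So the $i$-th summand equals $K_i-\re(u_i-\bar u_i)\cdot\pi_i+o(1)\sigma$. Since $\pi_i^2\leq C_mK_i(K_i+1)$, the expectation of the middle term is at most
$$
C_m\frac\ell t\,\|(K_i+1)^{1/2}\Xi\|\,\|K_i^{1/2}\Xi\|\leq o(1)(K_i+\lambda)[\Xi].
$$
This proves~(\ref{compare}). With~(\ref{ims}) and~(\ref{Gcrude}), it gives~(\ref{coercive}).

We note a consequence. Conjugating $\GG_t+\lambda\geq0$ by $e^{\pm irF(x)}$, with $F$ real, gives
\begin{equation}
\label{gauge}
\pm\sum_i\re\nabla_iF\cdot(v_i-u_i)\leq\frac{\GG_t+\lambda}{r}+\frac{r|\nabla F|^2}{2m}\qquad(r>0).
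\end{equation}
In particular, $\pm i[\GG_t,\chi_z]\leq o(1)(\GG_t+\lambda)$.

The left side of~(\ref{hard}) is a nonnegative form, bounded by $C(\GG_t+\lambda)$. So it suffices to treat $\phi\in\ran\one(\GG_t\leq Z\lambda)$. The projection $\Pi_i$ commutes with every term of $\GG^z$ except $K_i$. By~(\ref{K1}),
$$
K_i^\perp[\Xi_z]\leq\re\langle\Pi_i^\perp\Xi_z,\GG^z\Xi_z\rangle+o(1)\GG^z[\Xi_z].
$$
Now use the polarized form of~(\ref{compare}), commute $\chi_z$ with $\GG_t$, and sum over $z$. We obtain
$$
\sum_zK_i^\perp[\Xi_z]\leq\re\Big\langle\sum_z\chi_zJ_z^*\Pi_i^\perp\Xi_z,\ \GG_t\phi\Big\rangle+C\theta_0Z\lambda .
$$
Here $\|\GG_t\phi\|\leq Z\lambda$. Finally $K_i^\perp\geq cM\lambda\,\Pi_i^\perp$, so that $\sum_z\|\Pi_i^\perp\Xi_z\|^2\leq CZ/M$. $\blacksquare$

\section{Decay of $\GG_t$: proof of Proposition~\ref{decay}}
\label{secdecay}

\subsection{Admissible states}

\begin{lem}
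\label{speed}
Let $F\in\mathcal C_0^\infty(-\infty,\Sigma+2)$, let $X$ be a coordinate of $\pm x$, and let $r\geq Cm^{-1/2}|t|$. Then for all $n$ and $X_0$,
$$
\|\one(X>X_0+r)\,e^{-itH}F(H)\,\one(X<X_0)\|\leq C_{m,n,F}\langle r\rangle^{-n}.
$$
\end{lem}

\textsc{Proof:} In the exponential, replace $H$ by $A=HF_1(H)$, where $F_1$ is a fixed cutoff equal to $1$ on $[0,\Sigma+2]$. By the Helffer-Sj\"ostrand formula, $A(\tau)=e^{-i\tau X}Ae^{i\tau X}$ has bounded derivatives of all orders, and $\|A'\|\leq Cm^{-1/2}$. Truncate smoothly its Fourier transform in $\tau$ at $\sqrt r$, and do the same for $F(H)$. The errors are $O(r^{-n})$ for all $n$. Conjugating the truncated operators by $e^{X/\sqrt r}$, we bound the remaining term by
$$
C_m\exp\big(-\sqrt r+Cm^{-1/2}|t|/\sqrt r+C_m|t|/r\big).\qquad\blacksquare
$$

\medskip

We call $\phi$ \emph{admissible} at time $t$ if $\|\phi\|\leq1$, $\phi\in\ran\one(H\leq\Sigma+1)$, $\GG_t[\phi]<\infty$, and $\one(|x|_\infty>\nu t/5)\langle x\rangle^n\phi$ is negligible for every $n$. The constants implicit in the last condition will always come from Lemma~\ref{speed} and finitely many fixed cutoffs. Note that $m^{-1/2}\ll\nu$.

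The finiteness of $\GG_t$ along the flow, and the differentiations below, are justified by the formula
$$
\ba e^{-itH}=e^{-it(H+\omega)}\ba+ie\sum_i\int_0^te^{-i(t-r)(H+\omega)}G_{x_i}\cdot v_i\,e^{-irH}dr
$$
together with the bound $t\sh_t[G_{x_i}]\leq C(t+|x|)$.

Let $D=\sum_i\re x_i\cdot p_i+\dG(\sd)$. In the region $|x|_\infty\leq\nu t/4$,
\begin{equation}
\label{tG}
t\GG_t=tH-D+\sum_itL(x_i/t)+\dG(t\sh_t-t\omega+\sd).
\end{equation}
Hence $\pm i[H,\GG_t]\leq C_mt^{-1}(H+1)$ there. Elsewhere the same bound holds with $C_m\langle x\rangle$ in place of $C_mt^{-1}$.

Let $\|\phi\|\leq1$, with $\phi$ localized in $x$ as above. By the Helffer-Sj\"ostrand formula, $[\GG_t,F(H)]\phi=O(1/t)$ for $F\in\mathcal C_0^\infty$. We use the partition $F^2+(1-F^2)=1$, and the lower bound in~(\ref{coercive}). If $F$ is real and $\sqrt{1-F^2}$ is smooth, we get
\begin{equation}
\label{cutoff}
\GG_t[F(H)\phi]\leq\GG_t[\phi]+C\theta_0\lambda+C_{m,F}/t .
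\end{equation}
The constant $C_{m,F}$ is polynomial in finitely many derivatives of these two functions. By the IMS formula, (\ref{cutoff}) also holds for cutoffs in $x/t$, for any $\phi$ with $\|\phi\|\leq1$.

\subsection{The dilation inequality}

Write $\mathbf D=\partial_t+i[H,\cdot\,]$, at fixed $\lambda$.

\begin{lem}
\label{virial}
There is $C_0\geq1$ with the following property. Given $Z\geq1$ and $\theta>0$, if $M$, then $m$, then $t$ are large, every admissible $\phi$ satisfies, with $\mathsf G=\GG_t[\phi]+\lambda$,
\begin{gather*}
|D^{\rm loc}[\phi]|\leq\theta t\,\mathsf G,\\
\mathbf D(t\GG_t+D^{\rm loc})[\phi]\leq C_0\,\GG_t[\one(\GG_t>Z\lambda)\phi]+\theta\,\mathsf G .
\end{gather*}
\end{lem}

\textsc{Proof:} Only boxes in $|x|_\infty\leq\nu t/4$ contribute, up to negligible terms. In such a box, $\sU\iota_0b_i\iota_0^*\sU^*-\iota_ib_i\iota_i^*$ is peripheral of size $CR$. So the first bound follows from~(\ref{control}).

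\medskip

\emph{Step 1: the identity.} We use~(\ref{tG}) and $i[V+H_f,D]=V+H_f$. We also use $L(u)-u\cdot\nabla L(u)=-E(\nabla L(u))$. This gives
\begin{equation}
\label{identity}
\begin{split}
\mathbf D(t\GG_t+D^{\rm loc})=\sum_i\Big(&\frac m2v_i^2+\dG(i[\omega,b_i])-E(\nabla L(u_i))\\
&-\re v_i\cdot\big(p_i-\nabla_{x_i}D^{\rm loc}-\nabla L(u_i)\big)+\re v_i\cdot\Phi(g_i')\Big).
\end{split}
\end{equation}
Here $\sU\iota_0g_i'$ is a linear combination of the last two vectors of Lemma~\ref{onephoton}(d).

\medskip

\emph{Step 2: two bounds at high energy.} The second line of~(\ref{identity}) contains products of a velocity and a photon momentum. To control them we prove
\begin{equation}
\label{high}
\begin{aligned}
&\|(H+1)^{1/2}\varpi\sqrt\omega\,\ba\phi\|^2\leq C_M\mathsf G,\\
&\sum_{z:\,\sigma\leq4}\|\one(|\pi_i|>m)\pi_i\Xi_z\|^2\leq C_M\mathsf G .
\end{aligned}
\end{equation}
By~(\ref{cutoff}), the bound~(\ref{coercive}) applies to $H\phi$ and to resolvents of $H$ applied to $\phi$, with $C\mathsf G$ on the right side. For resolvents, the constant is polynomial in the inverse distance to the real axis.

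Let $B=\varpi\sqrt\omega\,\ba$. By Lemma~\ref{onephoton}(a) and~(\ref{control}), $\|B\phi\|^2\leq C\mathsf G$. Next,
$$
(H+\omega)B-BH=[H+\omega,\varpi]\sqrt\omega\,\ba+e\sum_i\varpi\sqrt\omega\,G_{x_i}\cdot v_i .
$$
The weight $\varpi$ has Lipschitz constant $C\sigma$ in $x$ and in $y$. Thus $\|[\omega,\varpi]\|\leq C\sigma$, by Calder\'on's commutator estimate. Also $\|\varpi\sqrt\omega G_{x_i}\|\leq C\sigma$. It follows that
$$
\|(H+1)^{-1/2}((H+\omega)B-BH)\psi\|\leq C_M\|(H+1)^{1/2}\varsigma^{1/2}\psi\| .
$$
Take $F\in\mathcal C_0^\infty$ with $F(H)\phi=\phi$, and write
$$
B\phi=F(H+\omega)B\phi+\big(BF(H)-F(H+\omega)B\big)\phi .
$$
The Helffer-Sj\"ostrand formula now gives the first bound in~(\ref{high}).

For the second, let $\widetilde H=\sum_iH_\sigma(P_i)+\dG(\iota_0\omega\iota_0^*)$. It commutes with $\pi_i$, and $|\pi_i|\leq C\widetilde H$ where $|\pi_i|>m$. So we have to bound $\one(|\pi_i|>m)\widetilde H\Xi_z$. Write
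$$
\widetilde H\Xi_z=J_z\chi_zH\phi+r_z .
$$
The first term is acceptable by~(\ref{K2}) and~(\ref{coercive}), applied to $H\phi$. The remainder $r_z$ has three parts.
\begin{itemize}
\item The part coming from $[\omega,\sU]$ is bounded by $C_M\|(H_f+1)^{1/2}B\chi_z\phi\|$, since this commutator is peripheral and of order $0$.
\item The part containing $\Phi(g_i)$ is bounded by $C_M\sqrt\sigma\|(H+1)\chi_z\phi\|$. Here we use $\|(1+\omega^{-1/2})g_i\|^2\leq C_M\sigma$, and $H_f^2+m\sum_iv_iH_fv_i\leq H^2+C$, which follows by expanding $H^2$.
\item The part coming from $V$ and $[H,\chi_z]$ is bounded, after summation over $z$, by $C_M\|(H+1)^{1/2}\varsigma^{1/2}\phi\|$.
\end{itemize}
Hence $\sum_z\|r_z\|^2\leq C_M\mathsf G$, and~(\ref{high}) is proved. With~(\ref{K2}), it also gives $\sum_z\|\pi_i\Xi_z\|^2\leq C_Mm\,\mathsf G$.

\medskip

\emph{Step 3: conclusion.} Localize~(\ref{identity}) to the boxes, at a cost $Cm^{-1/2}\varsigma$, and apply $J_z$. We make four replacements.
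\begin{itemize}
\item We replace $\nabla L(u_i)$ by $\bar p_i$, and $E$ by $E_\sigma$. The error is $\re(\nabla L(u_i)-\bar p_i)\cdot(v_i-u_i)+o(1)\sigma$. It contributes $o(1)\mathsf G$ by~(\ref{gauge}).
\item We replace $p_i-\nabla_{x_i}D^{\rm loc}$ by $P_i$. By Lemma~\ref{onephoton}(a) and (c), the error is at most $C\sum_z\|Bv_i\chi_z\phi\|\,\|B\chi_z\phi\|$. Commuting $v_i$ with $B$ and using~(\ref{high}), this is at most $C_Mm^{-1/2}\mathsf G$.
\item We replace $v_i$ by $\widetilde v_i$ and drop $g_i'$. The error is $o(1)\mathsf G$, by~(\ref{softform}) and the bound on $\pi_i\Xi_z$.
\item We replace $\dG(i[\omega,b_i])$ by the field energy of the $i$-th factor. By Lemma~\ref{onephoton}(c) and~(\ref{outer}), the error is at most $C\sum_zK_i^\perp[\Xi_z]+C\theta_0\mathsf G$, with $C$ independent of $M$.
\end{itemize}
What is left of the $i$-th term is
$$
H_\sigma(P_i)-E_\sigma(\bar p_i)-\widetilde v_i\cdot\pi_i=\EE_i-\frac{\pi_i^2}{2m}\leq\EE_i .
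$$
By~(\ref{K3}) and~(\ref{high}), the expectation of~(\ref{identity}) is thus at most $C\sum_{z,i}K_i^\perp[\Xi_z]+C\theta_0\mathsf G$. We conclude by~(\ref{hard}). $\blacksquare$

\medskip

For $\lambda=1$ we have $D^{\rm loc}=0$ and $K_i^\perp=0$. So the lemma holds for $\lambda>1$ as well, with $D^{\rm loc}=0$.

\subsection{One step in time}

\begin{lem}
\label{step}
Let $q\geq2$ and $\delta>0$. If $m$, then $T$, are large, the following holds. Let $\lambda\geq T^{-1+\epsilon}$, $\|\phi_0\|\leq1$ and $\GG_T[\phi_0]\leq\lambda$. Let
$$
\phi(t)=e^{-i(t-T)H}F_0(H)\zeta_0(x/T)\phi_0 .
$$
Here $F_0$ and $\zeta_0$ are fixed cutoffs as in~(\ref{cutoff}): $F_0=1$ on $[0,\Sigma]$ and vanishes above $\Sigma+\frac12$, while $\zeta_0(u)=1$ for $|u|_\infty\leq\nu/20$ and vanishes for $|u|_\infty\geq\nu/10$. Then for all $\mu>0$,
$$
\|\one(\GG_{qT}>\mu)\phi(qT)\|\leq\min\Big(1,\sqrt{\frac{5\lambda}{q\mu}}\Big)+\min\Big(\delta,\sqrt{\frac{C_q\lambda}{\mu}}\Big),
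$$
with $C_q$ independent of $\delta$.
\end{lem}

\textsc{Proof:} The state $\phi(t)$ is admissible on $[T,qT]$, and $\GG_T[\phi(T)]\leq2\lambda$ by~(\ref{cutoff}). Lemma~\ref{virial} and Gronwall's inequality give $\GG_{qT}[\phi(qT)]\leq C_q\lambda$. By Chebyshev's inequality, it now suffices to find $\phi'$ with
$$
\|\phi'\|\leq1,\qquad\|\phi'-\phi(qT)\|\leq\delta,\qquad\GG_{qT}[\phi']\leq4\lambda/q .
$$

Let $\eta=1/(C_0q)$ and $n=\lceil20/\eta\rceil$. Choose cutoffs $F_l,\zeta_l$, $1\leq l\leq n$, each equal to $1$ near the support of the previous one. We take them supported below $\Sigma+1$ and in $|u|_\infty<\nu/6$. Then choose $Z$ large and $\theta$ small, in terms of $n,q,\delta$. We may assume $C\theta_0\leq\theta$.

We follow the evolution, and stop it when
$$
\GG_t[\one(\GG_t>Z\lambda)\phi]>\eta\lambda .
$$
If there is no first such time, we stop at such a time so close to their infimum that the intervening growth is negligible. At the $l$-th stop, we replace $\phi$ by $F_l(H)\zeta_l(x/t)\one(\GG_t\leq Z\lambda)\phi$, and resume. The state remains admissible.

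By~(\ref{cutoff}), each stop lowers $t\GG_t[\phi]$ by at least $\eta T\lambda/2$. As long as $\GG_t[\phi]\leq5\lambda$, Lemma~\ref{virial} bounds the total increase of $t\GG_t[\phi]$ between stops by
$$
(C_0\eta+Cn\theta)\,qT\lambda\leq2T\lambda .
$$
Hence $-T\lambda\leq t\GG_t[\phi]\leq4T\lambda$ throughout, and there are at most $10/\eta$ stops. Each of them moves the state by at most $CZ^{-1/2}$ in norm. The state reached at time $qT$ is the required $\phi'$. $\blacksquare$

\subsection{Iteration}

Let $\psi=F(H)\psi_0$ be a unit vector, where $F\in\mathcal C_0^\infty(-\infty,\Sigma)$. We assume that $\psi_0$ has finitely many photons, and is smooth and compactly supported in $x$ and in $k\neq0$. Such vectors are dense in the unit sphere of $\ran\one(H<\Sigma)$. Put $\psi_T=e^{-iTH}\psi$, $\lambda_T=T^{-1+\epsilon}$ and
$$
\mathsf M(T)=\lambda_T^{1/4}+\sup_{\mu\geq\lambda_T}\mu^{1/4}\|\one(\GG_T>\mu)\psi_T\| .
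$$
This is finite, since $\GG_T[\psi_T]<\infty$.

Decompose $\psi_T=\sum_\lambda\psi^\lambda$, where $\lambda=2^l\lambda_T$, $l\geq0$. Here $\psi^\lambda$ is the spectral part $\lambda/2<\GG_T\leq\lambda$ for $l\geq1$, and the part $\GG_T\leq\lambda_T$ for $l=0$. Then $\|\psi^\lambda\|\leq2\lambda^{-1/4}\mathsf M(T)$. By Lemma~\ref{speed}, $\psi_T-F_0(H)\zeta_0(x/T)\psi_T$ is negligible. We apply Lemma~\ref{step} to each piece and sum the two geometric series. This gives
$$
\mathsf M(qT)\leq C\big(q^{-1/4}+\delta^{1/2}C_q^{1/4}\big)\mathsf M(T)+2\lambda_{qT}^{1/4}.
$$
Choose $q$ large, then $\delta$ small, so that the coefficient of $\mathsf M(T)$ is at most $\frac12q^{-(1-\epsilon)/4}$. These choices do not depend on $\psi$. Along $T=q^lT_0$, the ratio $\mathsf M(T)/\lambda_T^{1/4}$ is then bounded. Therefore
$$
\|\one(\GG_T>T^{-1+2\epsilon})\psi_T\|=O(T^{-\epsilon/4}).\qquad\blacksquare
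$$

\section{Scattering states: proof of Proposition~\ref{approx}}
\label{secapprox}

In this section $m$ is fixed, and all constants may depend on it.

\subsection{A small lemma on phase space}

\begin{lem}
\label{phase}
Let $F$ be Lipschitz, with values in operators on the photon variables. Then
$$
\|(F(\nabla E(p))-F(x/t))\xi\|\leq C\operatorname{Lip}(F)\big(\|(\nabla E(p)-x/t)\xi\|+t^{-1/2}\|\xi\|\big).
$$
The same holds with $p-\nabla L(x/t)$ in place of $\nabla E(p)-x/t$ on the right side.
\end{lem}

\textsc{Proof:} Apply the isometric coherent state transform with Gaussians of width $\sqrt t$. By Plancherel's theorem, it intertwines a Lipschitz function of $x/t$, or of $p$, with the corresponding multiplication operator on phase space. The error is at most $Ct^{-1/2}$ times the Lipschitz constant. For multiplication operators the inequality is clear. $\blacksquare$

\subsection{Removing the soft photons}

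Fix $t_0\geq T$ and let $t\in[t_0,2t_0]$. We freeze $\sigma=\sigma_{t_0}$, and the radius $t_0^{1-\gamma/2}$, in the definitions of $j$ and $\beta$. We work in the region
\begin{equation}
\label{region}
|x_i|\leq\tfrac32\nu t,\qquad|x_i-x_l|\geq ct/\Lambda\quad(i\neq l).
\end{equation}
Let $v_i^\sigma$ be the velocity with coupling $\kappa_\sigma G$. Set $H^\sigma=\sum_i\frac m2(v_i^\sigma)^2+H_f$ and $\mathcal W=e^{-iS_t}W(\beta_t)$. Then $\mathcal W^*mv_i\mathcal W=mv_i^\sigma+B_i$, where
$$
B_i=\Phi\big(-i\nabla_i\beta-e(1-\kappa_\sigma)G_{x_i}\big)+\im\langle\beta,\nabla_i\beta\rangle-2e\re\langle G_{x_i},\beta\rangle-\nabla_iS .
$$

The derivative $\mathcal D=\partial_t+\sum_iu_i\cdot\nabla_i$ annihilates $u$. By~(\ref{soliton}),
$$
(\omega-i\mathcal D)\beta=e\sum_iu_i\cdot(1-\kappa_\sigma)G_{x_i},\qquad\mathcal DS=\mathsf V .
$$
We expand the squares and write $v_i^\sigma=u_i+(v_i^\sigma-u_i)$. The linear field terms cancel, and we obtain
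\begin{equation}
\label{conj}
\mathcal W^*(H-i\partial_t)\mathcal W=H^\sigma-i\partial_t+\sum_i\Big(\re(v_i^\sigma-u_i)\cdot B_i+\frac{B_i^2}{2m}\Big)+\mathsf c,
\end{equation}
$$
\mathsf c=V-\mathsf V-e\sum_iu_i\cdot\re\langle(1+\kappa_\sigma)G_{x_i},\beta\rangle .
$$
In $\mathsf c$, the pairing of each charge with its own soliton field gives $\delta_\sigma(u_i)$. The other terms not containing $\kappa_\sigma$ cancel, by the definition of $\mathsf V$. Those containing $\kappa_\sigma$ are negligible, by nonstationary phase. Thus $\mathsf c=\sum_i\delta_\sigma(u_i)$, up to a negligible error.

Each scalar product in $\mathsf V$ is an oscillatory integral of $\widehat\rho^{\,2}$ times a function homogeneous of degree $-2$. Hence $|\nabla_u^n\mathsf V(t,tu)|\leq C\Lambda^{n+1}/t$. It follows that the coupling function and the scalar part of $B_i$ are $O(t^{-1+C\gamma})$. Those of $[v_l^\sigma,B_i]$ and $[H_f-i\partial_t,B_i]$ are $O(t^{-2+C\gamma})$. Here and below, $C$ in an exponent is an absolute constant.

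\subsection{An approximate solution}

Let $\xi=\PP_T\xi_0$ with $\|\xi_0\|\leq1$. Let $E^\flat$ be an even mollification of $E$ at scale $t_0^{-3/5}$, so that $E^\flat-E=O(t^{-6/5})$. Denote by $H_0^\flat$ the corresponding version of $H_0$.

In $L^2(\R^{3N})\otimes\FF^{\otimes(N+1)}$, define
$$
\Xi(t)=\prod_ie^{-ix_i\cdot P_f^{(i)}}\,\big(\Psi_\sigma(p_1)\otimes\dots\otimes\Psi_\sigma(p_N)\big)\,e^{-itH_0^\flat}\xi .
$$
Let $\Xi_i'(t)$ be the same vector with $\nabla\Psi_\sigma$ in the $i$-th factor. By~(\ref{match}), $\|\Xi_i'\|\leq Ct^{1/2}$. Up to negligible errors, these vectors have three properties.
\begin{itemize}
\item They are supported in~(\ref{region}). This follows by integration by parts in $p$, each derivative costing at most $t^{3/5}$. We may therefore insert a smooth cutoff to this region.
\item They contain at most $t^\gamma$ photons, by~(\ref{cloud}) and the definition of $\PP_T$. So each factor $\NN$, $H_f$ or $p_i$ costs at most $t^{C\gamma}$.
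\item The photons of the factor $i\geq1$ are fixed by $j_i$ and annihilated by $j_l$ for $l\neq i$, by~(\ref{cloud}). The photons of the factor $0$ are annihilated by $j_1,\dots,j_N$. Indeed, they have $|\sd-t\omega|\leq C\Lambda$, whereas $|k\cdot y-t\omega|\geq ct^\gamma$ on the support of the symbols of these operators.
\end{itemize}
By the last property, $1-jj^*$, $\omega j^*-j^*\omega$ and $\nabla_xj^*$ are negligible on the photons that are present. So are $j\kappa_\sigma G_{x_i}-\iota_i\kappa_\sigma G_{x_i}$ and $(j_i-1)\kappa_\sigma G_{x_i}$. By~(\ref{gamma}), $\Gamma(j^*)$ is therefore isometric on these vectors, and intertwines $\sum_iH_\sigma(P_i)+H_f^{(0)}$ with $H^\sigma$, up to negligible errors.

Put $\phi=\Gamma(j^*)\Xi$ and $\phi_i'=\Gamma(j^*)\Xi_i'$. We have $\|(\nabla E(P_i)-u_i)\Xi\|\leq C\Lambda t^{-1/2}$. So~(\ref{energy}) and Lemma~\ref{phase} give
$$
(H^\sigma-i\partial_t+\mathsf c)\phi=O(t^{-6/5}).
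$$
Differentiating the eigenvalue equation gives $(H_\sigma-E_\sigma)\nabla\Psi_\sigma=-(v-\nabla E_\sigma)\Psi_\sigma$. Hence
$$
(H^\sigma-i\partial_t)\phi_i'=-(v_i^\sigma-u_i)\phi+O(t^{-1/2+C\gamma}).
$$
The correction $\sum_iB_i\cdot\phi_i'$ has norm $O(t^{-1/2+C\gamma})$, and it cancels the only non-integrable term in~(\ref{conj}). All the new terms that it produces are $O(t^{-3/2+C\gamma})$. For $\gamma$ small, we conclude that
$$
(H-i\partial_t)\,\mathcal W\Big(\phi+\sum_iB_i\cdot\phi_i'\Big)=O(t^{-6/5}).
$$
Thus $e^{itH}\mathcal W\phi$ varies by $O(t_0^{-1/5})$ on $[t_0,2t_0]$.

It remains to compare $\mathcal W\phi$ with $\JJ_te^{-itH_0}\xi$. Replacing $E^\flat$ by $E$ costs $O(t^{-1/5})$. By Lemma~\ref{phase}, replacing $\Psi_\sigma(p_i)$ by $\Psi_\sigma(\nabla L(u_i))$ costs $C\Lambda(\sigma t)^{-1/2}\leq Ct^{-2\gamma/5}$.

Finally, we unfreeze the parameters. The change of $j$ is negligible, by~(\ref{gamma}). By~(\ref{match}), lowering $\sigma$ to $\sigma_t$ multiplies $\Psi_i$ by $W((\kappa_{\sigma_t}-\kappa_\sigma)e^{-ik\cdot x_i}f_{u_i})$, up to $O(\sqrt\sigma)$. This operator passes through $\Gamma(j^*)$, and its argument is exactly what $\beta$ loses. The phase in the Weyl relation is negligible: the diagonal scalar products are real, and the others are nonstationary.

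So $e^{itH}\JJ_te^{-itH_0}\xi$ varies by $O(t_0^{-2\gamma/5})$ on $[t_0,2t_0]$. Summing over dyadic $t_0\geq T$ proves the estimate. Since $\|\JJ_t\|\leq1$ and $\PP_T\to1$, the limit~(\ref{omega}) exists. It is isometric because $\|\phi\|\to\|\xi\|$.

\subsection{The intertwining relations}

The operator $F(x/t)$ commutes with $\JJ_t$, and $e^{itH_0}F(x/t)e^{-itH_0}$ converges strongly to $F(\nabla E(p))$. For $h$ as in (ii), $j_ie^{-it\omega}h$ is negligible when $i\geq1$. So $W(e^{-it\omega}h)$ passes through $\Gamma(j^*)$. Commuting it with $W(\beta_t)$ produces the phase in (ii), because $\langle e^{-it\omega}h,\beta_t\rangle=-\langle h,\sum_if_{u_i}\rangle$ for large $t$. This proves (ii).

For fixed $s$, we have $\beta_{t+s}-\beta_t=e^{-it\omega}(1-e^{-is\omega})\sum_if_{u_i}+O(t^{-1/2})$. The changes of $S$, $j$ and $\Psi_i$ tend to zero. The Weyl relation and the previous argument give
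\begin{align*}
e^{-isH}\Omega^+&=\mathop{\mbox{s-lim}}_{t\to\infty}e^{itH}\JJ_{t+s}e^{-i(t+s)H_0}\\
&=\Omega^+e^{i\im\langle f,(e^{-is\omega}-1)f\rangle}\,W\big((1-e^{-is\omega})f\big)\,e^{-isH_0}.
\end{align*}
The product to the right of $\Omega^+$ is $e^{-isH_{as}}$. This proves (i). $\blacksquare$

\section{States with small $\GG_T$: proof of Proposition~\ref{structure}}
\label{secstructure}

We use Section~\ref{secsplit} at time $T$, with $\lambda=T^{-1+2\epsilon}$. Keep only the good boxes on which $\varsigma(z)\leq\sqrt M\lambda$. By~(\ref{Gcrude}) and~(\ref{coercive}), the discarded boxes carry a squared norm at most $CM^{-1/2}+o(1)$. On the remaining ones, the charges are at mutual distance at least $c_MT^{1-2\epsilon}$, and $\sigma=\sigma(z)\leq C_M\lambda\ll\sigma_T$.

Write
$$
\Pi_1\cdots\Pi_N\Xi_z=\eta_z\otimes\bigotimes_ie^{-ix_i\cdot P_f}\Psi_\sigma(\bar p_i),\qquad\eta_z\in\HH .
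$$
By~(\ref{K1}) and~(\ref{coercive}), this projection changes $(\Xi_z)$ by at most $CM^{-1/2}$ in $\ell^2$ norm, and
\begin{equation}
\label{eta}
\sum_z\Big(\dG(\sh_T)[\eta_z]+\frac1m\|(p-\bar p)\eta_z\|^2\Big)\leq C\lambda .
\end{equation}

\medskip

\emph{Step 1: removing the Weyl operator.} Let $\beta'$ be defined as $\beta_T$, with $\sigma$ in place of $\sigma_T$. Put $h_i=(\kappa_\sigma-\kappa_{\sigma_T})e^{-ik\cdot x_i}f_{u_i}$, so that $\beta_T=\beta'+\sum_ih_i$. As in Lemma~\ref{onephoton}(d),
$$
\sU\iota_0\beta_T=\iota_0\beta'+\sum_i\iota_ih_i+r .
$$
Here $\|r\|\leq C_M\nu$, and $r$ decays rapidly in $\omega/\sigma$ and in $\min_i|y-x_i|/R$.

In the $s$ representation, $\sqrt\omega\beta'$ is bounded by
$$
C\sum_i\sigma\langle\sigma(s-n\cdot x_i)\rangle^{-1}+C\langle s-T\rangle^{-1}
$$
for $|s|\leq2T$, and by $CT/s^2$ beyond. Hence $\sh_T[\beta'+r_0]\leq C_M\lambda$.

We have $W(\beta_T)^*J_z^*=J_z^*W(-\sU\iota_0\beta_T)$. In the $i$-th factor, (\ref{match}) and~(\ref{cloud}) give
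$$
W(-h_i-r_i)\,e^{-ix_i\cdot P_f}\Psi_\sigma(\bar p_i)=\Psi_i+o(1),
$$
because $|\bar p_i-\nabla L(u_i)|\leq C_m\sqrt\sigma\ll\sqrt{\sigma_T}$. Set $\xi_z=e^{iS_T}W(-\beta'-r_0)\eta_z$. We have shown that
$$
\Big\|e^{iS_T}W(\beta_T)^*\phi-\sum_z\chi_zJ_z^*(\xi_z\otimes\Psi_1\otimes\dots\otimes\Psi_N)\Big\|\leq CM^{-1/4}+o(1).
$$

\medskip

\emph{Step 2: summing the boxes.} Let $\sU_0=\iota_0^*\sU^*\iota_0$ and $\xi'=\sum_z\chi_z\Gamma(\sU_0)\xi_z$. Then $\|\xi'\|\leq1$. Since $\sU_0^*\sh_T\sU_0\leq C\sh_T$, the bound~(\ref{eta}) yields
\begin{equation}
\label{xi}
\dG(\sh_T)[\xi']+\|(p-\nabla L(x/T))\xi'\|^2\leq C_m\lambda .
\end{equation}
Indeed, derivatives of $\chi_z$ cost $C_m\sqrt\lambda$. Those of $S_T$ and of the Weyl operator cost $T^{-1+C\gamma}(\NN+1)^{1/2}$, and $\NN\leq CT\dG(\sh_T)$ by~(\ref{hbounds}).

Next we compare two contractions from $\mathfrak k$ to $\hh$: the operator $\iota_0^*\sU^*$, and $j^*(\sU_0\oplus1\oplus\dots\oplus1)$. On the photons of $\Psi_i$, both act as the identity, up to negligible errors. On the copy $0$ they differ by $\sum_{i\geq1}j_i\sU_0$, and~(\ref{hbounds}) gives $\|j_i\sU_0h\|^2\leq C\sigma_T^{-1}\sh_T[h]$. We may restrict to $\NN\leq T^{3\epsilon}$, with an error $o(1)$. Then~(\ref{gamma}) bounds the squared difference by $C_mT^{3\epsilon}\lambda/\sigma_T=o(1)$. Therefore
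$$
\|\phi-\JJ_T\xi'\|\leq CM^{-1/4}+o(1).
$$

\medskip

\emph{Step 3: the cutoff $\PP_T$.} Let $\xi=e^{iTH_0}\xi'$. From~(\ref{xi}), (\ref{hbounds}) and Lemma~\ref{phase},
$$
\dG(\omega+\langle\sd\rangle)[\xi]\leq C_mT^{2\epsilon},\qquad\|x\xi\|\leq C_mT^{1/2+\epsilon}.
$$
Moreover, $\xi'$ is supported where $|u_i|\leq\frac9{10}\nu$ and $|u_i-u_l|\geq c_MT^{-2\epsilon}$. By Lemma~\ref{phase}, $(1-\zeta_T(p))\xi\to0$. Since $\Lambda=T^{10\epsilon}$, each factor of $\PP_T$ changes $\xi$ by $o(1)$. We conclude that
$$
\|\phi-\JJ_Te^{-iTH_0}\PP_T\xi\|\leq CM^{-1/4}+o(1).
$$
This is less than $\frac12$ if $M$, then $m$, then $T$ are large. $\blacksquare$

\begin{thebibliography}{99}

\bibitem{beals} R. Beals, Characterization of pseudodifferential operators and applications, Duke Math. J. 44 (1977).

\bibitem{bdg} V. Beaud, W. Dybalski, G. M. Graf, Infraparticle states in the massless Nelson model -- revisited, arXiv:2105.05723.

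\bibitem{bn} F. Bloch, A. Nordsieck, Note on the radiation field of the electron, Phys. Rev. 52 (1937).

\bibitem{cfp1} T. Chen, J. Fr\"ohlich, A. Pizzo, Infraparticle scattering states in non-relativistic QED: I. The Bloch-Nordsieck paradigm, Comm. Math. Phys. 294 (2010).

\bibitem{cfp2} T. Chen, J. Fr\"ohlich, A. Pizzo, Infraparticle scattering states in non-relativistic QED: II. Mass shell properties, J. Math. Phys. 50 (2009).

\bibitem{dgk} W. De Roeck, M. Griesemer, A. Kupiainen, Asymptotic completeness for the massless spin-boson model, Adv. Math. 268 (2015).

\bibitem{derezinski} J. Derezi\'nski, Asymptotic completeness of long-range $N$-body quantum systems, Ann. of Math. 138 (1993).

\bibitem{dp1} W. Dybalski, A. Pizzo, Coulomb scattering in the massless Nelson model I. Foundations of two-electron scattering, arXiv:1302.5001.

\bibitem{dp4} W. Dybalski, A. Pizzo, Coulomb scattering in the massless Nelson model IV. Atom-electron scattering, arXiv:1902.08799.

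\bibitem{fs} J. Faupin, I. M. Sigal, On Rayleigh scattering in non-relativistic quantum electrodynamics, Comm. Math. Phys. 328 (2014).

\bibitem{frohlich} J. Fr\"ohlich, On the infrared problem in a model of scalar electrons and massless, scalar bosons, Ann. Inst. H. Poincar\'e A 19 (1973).

\bibitem{fgs} J. Fr\"ohlich, M. Griesemer, B. Schlein, Asymptotic completeness for Compton scattering, Comm. Math. Phys. 252 (2004). The partitions of Fock space used there, and here, come from J. Derezi\'nski, C. G\'erard, Rev. Math. Phys. 11 (1999).

\bibitem{fp} J. Fr\"ohlich, A. Pizzo, Renormalized electron mass in nonrelativistic QED, Comm. Math. Phys. 294 (2010).

\bibitem{germain} P. Germain, Finite energy scattering for the Lorentz-Maxwell equation, arXiv:0806.4153.

\bibitem{gv} J. Ginibre, G. Velo, On a class of nonlinear Schr\"odinger equations. II. Scattering theory, general case, J. Funct. Anal. 32 (1979).

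\bibitem{graf} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).

\bibitem{hormander} L. H\"ormander, The analysis of linear partial differential operators III, Springer, 1985.

\bibitem{ikm} V. Imaikin, A. Komech, N. Mauser, Soliton-type asymptotics for the coupled Maxwell-Lorentz equations, Ann. Henri Poincar\'e 5 (2004).

\bibitem{kf} P. P. Kulish, L. D. Faddeev, Asymptotic conditions and infrared divergences in quantum electrodynamics, Theor. Math. Phys. 4 (1970).

\bibitem{pizzo1} A. Pizzo, One-particle (improper) states in Nelson's massless model, Ann. Henri Poincar\'e 4 (2003).

\bibitem{pizzo2} A. Pizzo, Scattering of an infraparticle: the one particle sector in Nelson's massless model, Ann. Henri Poincar\'e 6 (2005).

\bibitem{spohn} H. Spohn, Dynamics of charged particles and their radiation field, Cambridge University Press, 2004.

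\bibitem{yafaev} D. R. Yafaev, Wave operators for the Schr\"odinger equation, Theor. Math. Phys. 45 (1980).

\end{thebibliography}

\end{document}
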